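\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\loc}{\mathrm{loc}}

\title[$L^2$-Stability for the DNLS equation]{Orbital and Asymptotic Stability of Solitons for the Derivative Nonlinear Schr\"odinger Equation in the $L^2$ Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every multi-soliton of the derivative nonlinear Schr\"odinger equation is orbitally stable in $L^2(\R)$. Repeated spectral parameters and algebraic solitons are allowed. The rate is Lipschitz for bright multi-solitons, and H\"older with the optimal exponent $1/4$ for the algebraic soliton. We also prove, for arbitrary data in $L^2(\R)$, that every long-time local limit of the solution is reflectionless. It follows that a 1-soliton is asymptotically stable in $L^2(\R)$ if and only if it travels to the right.
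\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study square-integrable perturbations of the solitons of the derivative nonlinear Schr\"odinger (DNLS) equation
\begin{equation}\label{DNLS}
iq_t+q_{xx}+i(|q|^2q)_x=0,
\end{equation}
a model for Alfv\'en waves in plasma and for short pulses in optical fibers. The mass $M(q)=\|q\|_2^2$ is conserved and scale invariant.

\medskip\noindent{\bf Global existence and main results.}
Solutions are understood in the following sense.

\begin{Proposition}[\cite{HKNV}]\label{gwp}
The flow of \eqref{DNLS} on Schwartz data extends to a jointly continuous flow $\R\times L^2(\R)\to L^2(\R)$.
\end{Proposition}

The equation is integrable \cite{KN}. It conserves the reciprocal transmission coefficient $a(k;q)$, which is holomorphic for $k$ in the upper half-plane $\C_+$. The zeros of $a$ are the \emph{eigenvalues} of $q$.

To each $\lambda\in\Lambda:=\C_+\cup(-\infty,0)$ corresponds a 1-soliton, unique up to translation and phase, with mass $4\arg\lambda$ and \emph{velocity} $-4\re\lambda$. It is called \emph{bright} if $\lambda\in\C_+$ and \emph{algebraic} if $\lambda<0$. For $\lambda=-1/4$ it is
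\[
e^{it/4}q_a(x-t),\qquad q_a(x)=2e^{ix/2}\frac{1-ix}{(1+ix)^2}.
\]
An \emph{$N$-soliton} with \emph{spectrum} $\lambda_1,\dots,\lambda_N\in\Lambda$ is obtained from zero by $N$ B\"acklund transformations, each of which adds a soliton (Section \ref{pre}). The $\lambda_j$ need not be distinct. The $N$-soliton is bright if they all lie in $\C_+$.

Below, $q$ is the solution with data $q_0\in L^2(\R)$, and distances are measured in $L^2(\R)$.

\begin{theorem}\label{T1}
Let $Q$ be an $N$-soliton with spectrum $\lambda_1,\dots,\lambda_N\in\Lambda$, and let $\varepsilon=\|q_0-Q\|_2$.

{\rm(i)} For each $\eta>0$ there is $\delta>0$ such that, if $\varepsilon<\delta$, then for every $t\in\R$ the function $q(t)$ is within $\eta$ of an $N$-soliton whose spectrum satisfies $|\lambda_j'-\lambda_j|<\eta$.

{\rm(ii)} Suppose that the spectrum lies in a compact set $K\subset\C_+$. There are $\varepsilon_0,C>0$, depending only on $K$ and $N$, such that for $\varepsilon\le\varepsilon_0$ there is a single $N$-soliton solution $\tilde Q$ with
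\[
\sup_{t\in\R}\|q(t)-\tilde Q(t)\|_2\le C\varepsilon .
\]
Its spectrum $\tilde\lambda_j$ consists of eigenvalues of $q_0$, and the coefficients of $\prod(k-\tilde\lambda_j)-\prod(k-\lambda_j)$ are at most $C\varepsilon$.
\end{theorem}

The linear rate fails for the algebraic soliton. Let $\mathcal O=\{e^{i\gamma}q_a(\cdot-y):\gamma,y\in\R\}$.

\begin{theorem}\label{T2}
If $\dist(q_0,\mathcal O)$ is small enough, then
\[
\sup_{t\in\R}\dist(q(t),\mathcal O)\le C\dist(q_0,\mathcal O)^{1/4}.
\]
The exponent is optimal: there are $f\in C_c^\infty(\R)$ and $c>0$ such that, for $q_0=q_a+sf$ and all small $s>0$, we have $\liminf_{t\to\infty}\dist(q(t),\mathcal O)\ge cs^{1/4}$.
\end{theorem}

The next result needs no smallness, decay or spectral assumption.

\begin{theorem}\label{T3}
Let $q_0\in L^2(\R)$, $t_n\to+\infty$ and $x_n/t_n\to v\in[-\infty,\infty]$. Then $q(t_n,\cdot+x_n)$ is precompact in $L^2_{\loc}$, and each limit $q_\infty$ is reflectionless: $a(\cdot;q_\infty)$ is a Blaschke product. Its zeros are eigenvalues of $q_0$ with velocity $v$, with no larger multiplicity.

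If there are finitely many zeros, then $q_\infty$ is a multi-soliton or zero. In particular, $q_\infty=0$ if $M(q_0)<4\pi$ and no eigenvalue of $q_0$ has velocity $v$.
\end{theorem}

We call a 1-soliton $Q$ \emph{asymptotically stable} if, for every $q_0$ close enough to $Q$ in $L^2(\R)$, there are a 1-soliton $Q_+$ and real functions $y,\gamma$ with
\[
e^{-i\gamma(t)}q(t,\cdot+y(t))\to Q_+\quad\text{in }L^2_{\loc}\text{ as }t\to+\infty .
\]

\begin{theorem}\label{T4}
{\rm(i)} A 1-soliton, bright or algebraic, is asymptotically stable if and only if its velocity is positive.

{\rm(ii)} In Theorem \ref{T1}{\rm(ii)}, with $\varepsilon_0$ small, suppose that no eigenvalue of $q_0$ other than the $\tilde\lambda_j$ has velocity $v$. This always holds if $v\ge0$. Then each limit $q_\infty$ in Theorem \ref{T3} is zero or a bright multi-soliton formed from those $\tilde\lambda_j$ that have velocity $v$. It lies within $C\varepsilon$ of any limit of $\tilde Q$ along the same sequence.
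\end{theorem}

\begin{remark}
Some questions remain open. Theorem \ref{T1}(i) gives no rate when $N\geq2$ and an algebraic soliton is present, and it lets the spectrum move slightly. Theorem \ref{T3} does not describe the radiation, nor the velocities of possible algebraic components of $q_\infty$.
\end{remark}

\noindent{\bf Prior work and motivation.}
Bright 1-solitons are orbitally stable in $H^1$ by the work of Guo and Wu \cite{GW} and of Colin and Ohta \cite{CO}. Le Coz and Wu \cite{LW} treated well separated multi-solitons in $H^1$, under conditions on their parameters. Yang, Fan and Liu \cite{YFL} proved $L^2$-orbital stability of the bright 1-soliton. Their theorem is our starting point, and it is the case $N=1$ of Theorem \ref{T1}(ii).

For the algebraic soliton, Kwon and Wu \cite{KW} obtained a stability result up to scaling. Recently Shen, Wu and Yang \cite{SWY} proved its orbital stability in $H^1$ by a compactness argument. Theorem \ref{T2} lowers the regularity to $L^2$ and finds the sharp rate.

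Soliton resolution for \eqref{DNLS} is due to Jenkins, Liu, Perry and Sulem \cite{JLPS}, for generic data in the weighted space $H^{2,2}$. Without weights, the closest analogue of Theorems \ref{T3} and \ref{T4} that we know is the work of Badreddine, Killip and Vi\c san \cite{BKV} on the Benjamin--Ono equation. It rests on G\'erard's explicit formula for that equation.

Several ideas used below come from earlier papers.
\begin{itemize}
\item Removing solitons and then restoring them is the scheme of Mizumachi and Pelinovsky \cite{MP}, followed in \cite{CP,YFL,SWY}.
\item Koch and Tataru \cite{KT} proved uniform stability of NLS multi-solitons with multiplicities. The functional in Lemma \ref{quad} is in their spirit. The splitting in Proposition \ref{glue} is modeled on Killip and Vi\c san \cite{KV}.
\item Counting eigenvalues by mass is due to Bahouri and Perelman \cite{BP}. The differential identities for the B\"acklund transformation appear in \cite{HKV}, and were used near the negative axis in \cite{SWY}.
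\item The bifurcation of the embedded eigenvalue of $q_a$ was studied by Klaus, Pelinovsky and Rothos \cite{KPR}.
\item Theorem \ref{T3} is a dynamical analogue of Remling's theorem on reflectionless limits \cite{Re}. The use of small tails in Lemma \ref{bv} adapts an argument of Sylvester and Winebrenner \cite{SW}.
\end{itemize}

Section \ref{pre} sets up the B\"acklund transformation. Section \ref{down} removes the solitons and Section \ref{up} restores them. Section \ref{long} proves Theorem \ref{T3}, and Section \ref{proofs} proves the other three theorems.

\medskip\noindent{\bf Notations.}
\begin{itemize}
\item $\|\cdot\|_p$ is the $L^p(\R)$ norm, $\langle x\rangle=(1+x^2)^{1/2}$, and $A\lesssim B$ means $A\le CB$.
\item $e_1,e_2$ is the standard basis of $\C^2$, and $\sigma_3=\operatorname{diag}(1,-1)$. Matrices carry the operator norm.
\item $\Omega_\pm=\{k\in\C_+:\pm\re k>0\}$. A \emph{closed sector} is a set $\{k\neq0:\omega\le\arg k\le\pi-\omega\}$ with $\omega>0$.
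\item We write $\varphi=\arg\lambda\in(0,\pi]$ and $\varphi_j=\arg\lambda_j$.
\end{itemize}

\section{Preliminaries}\label{pre}

Let $k=z^2$, with $z$ in the closed first quadrant. The Lax pair is $\Phi_x=X(q)\Phi$, $\Phi_t=T(q)\Phi$, where
\begin{gather*}
X(q)=-ik\sigma_3+zU,\qquad U=\begin{pmatrix}0&q\\-\bar q&0\end{pmatrix},\\
T(q)=-2ik^2\sigma_3+2z^3U+ik|q|^2\sigma_3+iz\sigma_3U_x-z|q|^2U.
\end{gather*}
Its transfer matrices are entire in $z$. They lie in $SU(2)$ for $k>0$ and in $SU(1,1)$ for $k<0$.

For $u\in L^2$ and $k\in\C_+$, the Jost functions $\psi_\pm(x,k;u)$ are defined by requiring that $e^{\pm ikx}\psi_\pm$ solve $\Phi_x=X(u)\Phi$, with $\psi_-(-\infty)=e_1$ and $\psi_+(+\infty)=e_2$. Then $a(k;u)=\det(\psi_-,\psi_+)$. The following facts are known; see \cite{BP,HKV}, and \cite{YFL} for the small-data bounds.

\begin{Proposition}\label{known}
{\rm(a)} The functions $\psi_\pm$ are holomorphic in $k$ and Lipschitz on bounded sets of $L^2$, locally uniformly in $k$. The function $a$ is conserved. It extends to an entire function of $(u,\bar u)\in L^2\times L^2$, which is bounded on bounded sets uniformly in each closed sector. In such a sector, $a\to1$ as $k\to0$ and $a\to e^{-iM(u)/2}$ as $k\to\infty$.

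For small $\|u\|_2$ and $k$ in a closed sector, $|(\psi_-,\psi_+)-I|\lesssim\|u\|_2$, and the off-diagonal entries are $O(|z|\,e^{-2\im k|\cdot|}*|u|)$.

{\rm(b)} For Schwartz $u$, the $\psi_\pm$ are bounded and continuous on $\overline{\C_+}$, and $a\to e^{-iM(u)/2}$ as $k\to\infty$ there. For a Schwartz solution, $e^{\pm i\theta}\psi_\pm$ solve both Lax equations, where $\theta=kx+2k^2t$.

{\rm(c)} Let $u$ be Schwartz, and let $a$ have no zero on the ray $\arg k=\omega$. Then the number of zeros with $\arg k>\omega$ is $(M(u)+2\Delta_\omega)/4\pi$, where $\Delta_\omega$ is the increment of $\arg a$ along the ray from $0$ to $\infty$.

{\rm(d)} A bounded $L^2$-equicontinuous set of Schwartz data has $L^2$-equicontinuous orbits. By approximation, the orbit of every $L^2$ solution is $L^2$-equicontinuous.
\end{Proposition}

For $\psi=\psi_-$ we have
\[
\partial_x|\psi|^2\le4\im z\,|u\psi_1\psi_2|-4\im k\,|\psi_2|^2\le\tfrac12\tan(\arg z)|u|^2|\psi|^2 .
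\]
The function $\psi_+$ is similar. Hence
\begin{equation}\label{bound}
|\psi_\pm|^2\le\exp\big(\tfrac12M(u)\tan(\arg z)\big).
\end{equation}

We write the B\"acklund transformation in a form that makes sense for all $\lambda=me^{i\varphi}\in\Lambda$. Let
\[
\Sigma_\lambda=\{(\vartheta,B)\in[-\varphi,\varphi]\times\C:\ |B|^2=2m(\cos\vartheta-\cos\varphi)\}.
\]
A \emph{step} with parameter $\lambda$ from $u\in L^2$ to $u^+$ is a solution $(\vartheta,B):\R\to\Sigma_\lambda$ of
\begin{equation}\label{step}
\vartheta'=2\im(\bar GB\bar u)-2|B|^2,\qquad B'=m(u-u^+),
\end{equation}
where $G=e^{i\vartheta}$ and $u^+=G^2u+2iGB$.

The system preserves $|B|^2-2m\cos\vartheta$, and the points $(\pm\pi,0)$ are stationary. So every initial point in $\Sigma_\lambda$ gives a step. The pair $(-\vartheta,-B)$ is a step from $u^+$ back to $u$. Put
\[
D=\begin{pmatrix}kG-m&zB\\-z\bar B&k\bar G-m\end{pmatrix}.
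\]
Direct computation gives
\begin{equation}\label{ids}
|u^+|^2=|u|^2-2\vartheta',\quad D_x=X(u^+)D-DX(u),\quad\det D=(k-\lambda)(k-\bar\lambda).
\end{equation}
Thus $u^+\in L^2$, $B\in H^1$, and $\vartheta(\pm\infty)\in\{-\varphi,\varphi\}$. The \emph{index} of the step is
\[
w=\frac{\vartheta(-\infty)-\vartheta(+\infty)}{2\varphi}\in\{-1,0,1\}.
\]
The Jost functions of $u^+$ are $D\psi_-/D_{11}(-\infty)$ and $D\psi_+/D_{22}(+\infty)$. Therefore
\begin{equation}\label{shift}
M(u^+)=M(u)+4w\varphi,\qquad a(k;u^+)=\mathfrak b_\lambda(k)^w\,a(k;u),
\end{equation}
where $\mathfrak b_\lambda(k)=e^{-2i\varphi}(k-\lambda)/(k-\bar\lambda)$. Note that $\mathfrak b_\lambda\equiv1$ if $\lambda<0$.

For $\lambda\in\C_+$, the kernel of $D$ at $k=\lambda$ is spanned by a solution $\Phi$ of $\Phi_x=X(u)\Phi$. Conversely, every nonzero solution generates a step by
\begin{equation}\label{classical}
G=\frac{\bar d}{d},\qquad B=-\frac{(\lambda-\bar\lambda)\Phi_1\bar\Phi_2}{d},\qquad d=\sqrt\lambda\,|\Phi_1|^2+\overline{\sqrt\lambda}\,|\Phi_2|^2 .
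\end{equation}
Up to the sign of $u^+$, this is the classical transformation. An eigenfunction gives $w=-1$, and we then say that the step \emph{removes} the eigenvalue. By successive removal, the sum of $4\arg\lambda$ over the eigenvalues of $u$ is at most $M(u)$.

We use the standard Darboux covariance \cite{Im,XHW,PSS}. If $u$ is a Schwartz solution and $\Phi$ solves both Lax equations, then $u^+$ is a Schwartz solution and $D_t=T(u^+)D-DT(u)$.

A \emph{chain} is a sequence of steps $u_0\to u_1\to\dots\to u_N$. It is \emph{full} if every index is $1$. An \emph{$N$-soliton} is the end of a full chain of length $N$ from $u_0=0$, and its spectrum is the list of parameters. For example, $q_a$ is given by $\lambda=-1/4$ and
\begin{equation}\label{alg}
G=\frac{1-ix}{1+ix},\qquad B=\frac{-ie^{ix/2}}{1+ix}.
\end{equation}

\begin{lemma}\label{limit}
Consider steps from $u^n$ with parameters $\lambda^n$, where $u^n\rightharpoonup u$ in $L^2$. The following holds along a subsequence.

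{\rm(a)} If $\lambda^n\to\lambda\in\Lambda$, the steps converge locally uniformly to a step from $u$, and $(u^n)^+\rightharpoonup u^+$. If $u^n\to u$ in $L^2_{\loc}$, then $(u^n)^+\to u^+$ in $L^2_{\loc}$.

{\rm(b)} If $|\lambda^n|\to0$ or $|\lambda^n|\to\infty$, then $(u^n)^+\rightharpoonup e^{i\gamma}u$ for some $\gamma\in\R$.
\end{lemma}

\begin{proof}
In case (a), the steps are bounded in $H^1_{\loc}$, and \eqref{step} is affine in $(u,\bar u)$. So we can pass to the limit.

For (b), note that $|B|\le2\sqrt m$. If $m\to\infty$, then $u^+-u=-B'/m$ tends weakly to zero. If $m\to0$, then $B\to0$ uniformly and $\vartheta$ tends locally uniformly to a constant.
\end{proof}

\section{From a perturbed multi-soliton to a small solution}\label{down}

The function $a$ does not detect algebraic solitons, so we first check that the spectrum is well defined.

\begin{lemma}\label{unique}
For a chain from $0$ to $Q$, with parameters $\lambda_j$ and indices $w_j$, the formal sum $\sum_jw_j[\lambda_j]$ depends only on $Q$.
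\end{lemma}

\begin{proof}
By \eqref{shift}, $a(\cdot;Q)$ determines the part of the sum in $\C_+$.

Let $D=D_N\cdots D_1$. The first component of $\psi_-(x,k;Q)$ is $D_{11}(x)/D_{11}(-\infty)$. This rational function of $k$ is therefore determined by $Q$.

For $k<0$ different from the $\lambda_j$, each $x\mapsto D_j/|k-\lambda_j|$ is a path in $SU(1,1)$ with diagonal endpoints. Such a path is homotopic to a diagonal one, with the endpoints fixed. So the increment of the argument of the $(1,1)$ entry is additive under products. Hence $Q$ determines the sum over $j$ of the increments in $x$ of $\arg(kG_j-m_j)$.

If $\lambda_j\in\C_+$, this increment is continuous in $k<0$. If $\lambda_j<0$, it equals $-2\pi w_j$ for $k<\lambda_j$ and $0$ for $k>\lambda_j$. The jumps of the sum thus determine the remaining part.
\end{proof}

\begin{lemma}\label{recog}
Let $Q\in L^2$, and suppose that $a(\cdot;Q)$ is a finite Blaschke product. Then $Q$ is an $N$-soliton for some $N\ge0$. If $u^n\to Q$ in $L^2$ with $u^n$ Schwartz, then along a subsequence $u^n$ has $N$ eigenvalues converging to the spectrum of $Q$. Removing them leaves functions $r^n\to0$ in $L^2$.
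\end{lemma}

\begin{proof}
Write $a(\cdot;Q)=\mathfrak b_{\lambda_1}\cdots\mathfrak b_{\lambda_J}$ with $\lambda_j\in\C_+$. Choose $\omega\in(0,\pi)$ smaller than every $\varphi_j$. For $Q$ we have $\Delta_\omega=\sum2(\pi-\varphi_j)$.

The functions $a(\cdot;u^n)$ converge uniformly on closed sectors. By Proposition \ref{known}(c), for large $n$ they have a fixed number $N$ of zeros with $\arg k>\omega$, and
\[
M(Q)=4\sum_{j\le J}\varphi_j+4\pi(N-J).
\]
Of these zeros, $J$ converge to the $\lambda_j$, and the arguments of the others tend to $\pi$. After removing them, \eqref{shift} gives $M(r^n)\to0$.

Apply Lemma \ref{limit} successively to the steps from $r^n$ to $u^n$. In the limit, a step of type (b) adds no mass, and a step of type (a) adds at most $4\lim\varphi^n_j$. But $M(Q)=4\sum_{j\le N}\lim\varphi_j^n$. So all steps are of type (a), and the limit chain is full. Its parameters are the spectrum of $Q$ by Lemma \ref{unique}.
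\end{proof}

By \eqref{shift} and these two lemmas, the end of \emph{any} chain from $0$ is a multi-soliton (possibly zero) with spectrum $\sum w_j[\lambda_j]$. We next give two quantitative versions of Lemma \ref{recog}.

\begin{lemma}\label{quad}
Let $K\subset\C_+$ be compact, and let $O\supset K$ be an open disc with $\overline O\subset\C_+$. Let $Q$ be an $N$-soliton with spectrum in $K$, and let $\varepsilon=\|u-Q\|_2$ be small. Then $u$ has exactly $N$ eigenvalues $\tilde\lambda_j$ in $O$. Their elementary symmetric functions differ from those of $Q$ by $O(\varepsilon)$, and
\[
0\le E(u):=M(u)-4\sum\arg\tilde\lambda_j\lesssim\varepsilon^2 .
\]
The constants depend only on $K$, $O$ and $N$.
\end{lemma}

\begin{proof}
We have $M(Q)\le4\pi N$, and $|a(\cdot;Q)|\ge c$ on $\partial O$. Rouch\'e's theorem gives the count.

For $F(k)=k^p$ or $\log k$, the sum $\sum F(\tilde\lambda_j)$ is the integral of $Fa'/(2\pi ia)$ over $\partial O$. By Proposition \ref{known}(a), it extends to a bounded holomorphic function on a ball of fixed radius about $(Q,\bar Q)$. So the power sums are Lipschitz, and $E$ has bounded second derivatives.

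Finally, $E\ge0$, since it is the mass left after removal. Also $E(Q)=0$. Thus $Q$ is a critical point of $E$, and $E(u)\lesssim\varepsilon^2$.
\end{proof}

\begin{lemma}\label{sqrt}
Let $u$ be Schwartz, with $\varepsilon=\|u-q_a\|_2$ small. Then $u$ has exactly one eigenvalue $\lambda$ in $\Omega_-$. It tends to $-1/4$ as $\varepsilon\to0$, and
\[
(M(u)-4\varphi)+(\pi-\varphi)\lesssim\sqrt\varepsilon .
\]
\end{lemma}

\begin{proof}
Lemma \ref{recog} gives an eigenvalue tending to $-1/4$. There is too little mass for a second one in $\Omega_-$. Since $M(u)=4\pi+O(\varepsilon)$, it suffices to prove $\eta:=\im\lambda\lesssim\sqrt\varepsilon$.

Let $D$ be the matrix of \eqref{alg}, and let $\hat D=-D/(k+\frac14)$. Then $\det\hat D=1$. At $k=\lambda$ we have $|\hat D^{\pm1}|\lesssim1+(\eta\langle x\rangle)^{-1}$.

If $\Phi$ is the eigenfunction of $u$, then $Y=\hat D^{-1}\Phi$ is a nonzero bounded solution of
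\[
Y'=-i\lambda\sigma_3Y+VY,\qquad|V|\lesssim\big(1+\eta^{-2}\langle x\rangle^{-2}\big)|u-q_a| .
\]
The equation with $V=0$ has no nonzero bounded solution. Therefore
\[
|Y(x)|\lesssim\int e^{-\eta|x-y|}|V(y)||Y(y)|\,dy.
\]
Taking the supremum in $x$ gives $1\lesssim\varepsilon\eta^{-1/2}+\varepsilon\eta^{-2}$. Hence $\eta\lesssim\sqrt\varepsilon$.
\end{proof}

\section{From a small solution back to a perturbed multi-soliton}\label{up}

We begin with bright spectrum. The maximum principle in $k$ makes the estimates insensitive to collisions of eigenvalues.

\begin{Proposition}\label{lip}
Let $K\subset\C_+$ be compact. Let $q$ be a Schwartz solution with eigenvalues $\lambda_1,\dots,\lambda_N\in K$, none listed more often than its multiplicity. Suppose that $\delta^2=M(q)-4\sum\varphi_j$ is small. Then there is an $N$-soliton solution $\tilde Q$ with this spectrum such that $\sup_t\|q(t)-\tilde Q(t)\|_2\lesssim\delta$. The constants depend only on $K$ and $N$.
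\end{Proposition}

\begin{proof}
Remove the eigenvalues by means of $e^{-i\theta}\psi_-$, and reverse the steps. This gives a full chain of Schwartz solutions $u_0\to\dots\to u_N=q$ with $M(u_0)=\delta^2$. The $j$-th step is generated by a solution of both Lax equations for $u_{j-1}$.

Take a disc $O$ as in Lemma \ref{quad}. We construct a chain of solutions $0=\tilde u_0\to\dots\to\tilde u_N$ and matrices $g_j(t,x,k)$, holomorphic near $\overline O$, with
\[
\partial_xg_j=X(u_j)g_j-g_jX(\tilde u_j),\qquad\partial_tg_j=T(u_j)g_j-g_jT(\tilde u_j).
\]
Let $h_j(t,x)$ be the maximum over $\overline O$ of the moduli of the off-diagonal entries of $g_j$. We also require, uniformly in $t$,
\begin{equation}\label{ind}
\|u_j-\tilde u_j\|_2+\sup_{x\in\R,\,k\in\overline O}|g_j-I|+\|h_j\|_2\lesssim\delta .
\end{equation}
By Proposition \ref{known}, we may take $g_0=(\psi_-,\psi_+)$, the Jost matrix of $u_0$.

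Suppose that $g=g_{j-1}$ has been constructed, and write $h=h_{j-1}$. Let $\Phi$ generate the $j$-th step, with data $G,B,D$. Then $\tilde\Phi=g(\lambda_j)^{-1}\Phi$ solves the Lax pair of $\tilde u_{j-1}$. It generates a step to a solution $\tilde u_j$, with data $\tilde G,\tilde B,\tilde D$.

For $i=1,2$ we have $\tilde\Phi_i=(1+O(\delta))\Phi_i+O(h|\Phi|)$. Since $|d|\gtrsim|\Phi|^2$ in \eqref{classical}, it follows that
\[
|\tilde G-G|\lesssim\delta,\qquad|\tilde B-B|\lesssim h+\delta|B| .
\]
Also $2\|B\|_2\le\|u_j\|_2+\|u_{j-1}\|_2\lesssim1$. Hence $\|u_j-\tilde u_j\|_2\lesssim\delta$. By \eqref{shift}, the new step has index $1$.

Set $g_j=Dg\tilde D^{-1}$, which satisfies the two differential equations. The matrix $\tilde D^{-1}$ has a simple pole at $\lambda_j$, and its residue has range $\C\tilde\Phi$. There $Dg\tilde\Phi=D\Phi=0$, so the pole of $g_j$ is removable.

On $\partial O$ we have $|\det\tilde D|\gtrsim1$. Thus $g_j-I=(Dg-\tilde D)\tilde D^{-1}$ is $O(\delta)$ there, and its off-diagonal entries are $O(h+\delta|B|)$. The maximum principle extends both bounds to $O$. This proves \eqref{ind}, and we take $\tilde Q=\tilde u_N$.
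\end{proof}

When the spectrum approaches the negative axis, we use compactness.

\begin{Proposition}\label{glue}
Let $f^n$ be the end of a full chain from $r^n$, with parameters $\lambda_j^n\to\lambda_j\in\Lambda$, $1\le j\le N$. Suppose that $\|r^n\|_2\to0$, and let $\eta>0$. Along a subsequence, $f^n$ is within $\eta$ of a bright $N$-soliton whose spectrum satisfies $|\lambda_j'-\lambda_j|<\eta$.
\end{Proposition}

\begin{proof}
The functions $Z^n=\sum_j|B_j^n|$ are bounded in $L^2$. Suppose that $Z^n(y^n)\ge c>0$. After translation by $y^n$, Lemma \ref{limit} gives a limit chain from $0$ in which some $B_j$ is nonzero. The first such step produces a 1-soliton, so $\|B_j\|_2^2=\varphi_j$.

There can therefore be only finitely many such sequences that diverge from each other. Choose a maximal family $y_1^n,\dots,y_L^n$, along a subsequence. Let $Q_\ell$ and $w_j^\ell$ be the ends and the indices of the limit chains. By maximality,
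\[
\lim_{R\to\infty}\limsup_{n\to\infty}\ \sup\{Z^n(x):|x-y^n_\ell|\ge R\text{ for all }\ell\}=0 .
\]
On each interval of this exterior set, $\vartheta_j^n$ thus stays close to one of the two values $\pm\varphi_j$. It follows that $\sum_\ell w_j^\ell=1$. By the first identity in \eqref{ids}, $f^n$ has small mass on these intervals. Hence
\[
\Big\|f^n-\sum_\ell Q_\ell(\cdot-y_\ell^n)\Big\|_2\to0 .
\]
By Lemmas \ref{unique} and \ref{recog}, the $Q_\ell$ are multi-solitons, and their spectra together make up $\lambda_1,\dots,\lambda_N$.

Take a full chain for $Q_\ell$. Move its parameters slightly into $\C_+$, and adjust the initial points $(\vartheta_j,B_j)(0)$ accordingly. As this perturbation tends to zero, the new end $Q_\ell'$ converges locally to $Q_\ell$, and $\limsup M(Q_\ell')\le M(Q_\ell)$ by \eqref{shift}. So the convergence holds in $L^2$, and the new chain is eventually full. Fix bright multi-solitons $Q'_\ell$ for which the total error, in norm and in spectrum, is less than $\eta/2$.

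Let $u^n=\sum_\ell Q_\ell'(\cdot-y_\ell^n)$. Then $M(u^n)\to\sum M(Q'_\ell)$, and $a(\cdot;u^n)\to\prod a(\cdot;Q'_\ell)$ locally uniformly. For compactly supported summands the second limit follows by multiplying transfer matrices, and the general case follows by density.

So $u^n$ has $N$ eigenvalues converging to those of the $Q'_\ell$, and the mass left after their removal tends to zero. By Proposition \ref{lip}, $u^n$ is within $o(1)$ of a bright $N$-soliton with these eigenvalues.
\end{proof}

For a single step near the negative axis there is an explicit estimate.

\begin{Proposition}\label{rigid}
Consider a step of index $1$ from $r\in L^2$ to $u$, with parameter $\lambda=me^{i\varphi}$. Suppose that $M(r)+\pi-\varphi\le\delta^2$ with $\delta$ small, and let $y$ be a zero of $\vartheta$. Then, for some $\gamma\in\R$,
\[
\big\|u-e^{i\gamma}\sqrt{4m}\,q_a(4m(\cdot-y))\big\|_2\lesssim\delta .
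\]
\end{Proposition}

\begin{proof}
By the symmetries, we may assume that $m=1/4$, $y=0$ and $iB(0)>0$. We have $|\vartheta|<\pi$, because the points $(\pm\pi,0)$ are stationary. Put
\[
\tau=-\tan(\vartheta/2),\qquad\beta=(1+i\tau)Be^{-ix/2},\qquad c=\cos^2(\varphi/2)\le\delta^4 .
\]
Then $G=(1-i\tau)/(1+i\tau)$ and $|\beta|^2=1-c\langle\tau\rangle^2$. The system \eqref{step} becomes
\[
\tau'=|\beta|^2-\langle\tau\rangle^2\im(\bar GB\bar r),\qquad
e^{ix/2}\beta'=\tfrac12(1-G)r+i(\tau'-1)B .
\]
Since $|B|\le\langle\tau\rangle^{-1}$, we obtain
\[
|\tau'-1|\le c\langle\tau\rangle^2+\langle\tau\rangle|r|,\qquad|\beta'|\le c\langle\tau\rangle+2|r| .
\]

Let $L=\kappa\delta^{-2}$, where $\kappa$ is a small absolute constant, and let
\[
e(x)=\Big|\int_0^x|r|\,\Big|+\delta^4\langle x\rangle^2 .
\]
On $[-L,L]$ we have $e\lesssim\sqrt\kappa$. As $|\tau'|\le1+\langle\tau\rangle|r|$, Gronwall's inequality gives $\langle\tau\rangle\lesssim\langle x\rangle$ there. Integration then yields
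\[
|\tau-x|\lesssim\langle x\rangle e(x),\qquad|\beta+i|\lesssim e(x).
\]
In particular $|\tau-x|\le\langle x\rangle/2$. Since $u=G^2r+2i\beta e^{ix/2}(1-i\tau)(1+i\tau)^{-2}$, we get $|u-q_a|\lesssim|r|+e(x)/\langle x\rangle$. By Hardy's inequality,
\[
\|u-q_a\|_{L^2(-L,L)}\lesssim\delta+\delta^4L^{3/2}\lesssim\delta .
\]

For the tail, \eqref{ids} and $\tau(L)\gtrsim L$ give
\[
\int_L^\infty|u|^2\le\delta^2+2(\pi+\vartheta(L))\lesssim\delta^2+L^{-1}\lesssim\delta^2 .
\]
The left tail is similar, and the tails of $q_a$ also have mass $O(L^{-1})$.
\end{proof}

\section{From an arbitrary solution to its long-time limits}\label{long}

In this section $\psi_\pm[u]$ is the Jost function at $x=0$, regarded as a function of $k$. We write $\psi_-=(\alpha_-,\beta_-)^T$ and $\psi_+=(\beta_+,\alpha_+)^T$.

We use Hardy classes, the Smirnov class $N^+$ and the canonical factorization \cite{Ga}, transported conformally to sectors. For $0\not\equiv h\in H^\infty(\Omega_+)$, let $\sigma(h)$ be the restriction to $(0,\infty)$ of the measure of its singular inner factor. For a vector function, take the minimum over the nonzero components. Recall that $\sigma$ is additive under products and is determined locally. An atom at $k_0$ corresponds to a factor $\exp(-i\nu/(k-k_0))$, where
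\begin{equation}\label{atom}
\nu=\nu(h)=-\limsup_{y\downarrow0}\,y\log|h(k_0+iy)| .
\end{equation}

\begin{lemma}\label{bv}
Let $u\in L^2$.

{\rm(a)} $\psi_\pm[u]$ belongs to $H^\infty(\Omega_+)$ and to $N^+(\Omega_-)$.

{\rm(b)} The boundary values satisfy $|\alpha_\pm|^2+\operatorname{sgn}(k)|\beta_\pm|^2=1$ a.e.\ on $\R$. They depend continuously on $u\in L^2$, in the sense of local convergence in measure.

{\rm(c)} $\sigma(\psi_\pm[u])=0$.
\end{lemma}

\begin{proof}
We treat $\psi=\psi_-=(\alpha,\beta)^T$, which depends only on $u|_{x<0}$. Boundedness in $\Omega_+$ follows from \eqref{bound}.

Suppose first that $\delta=\|u\|_{L^2(-\infty,0)}$ is small. Put $P=\psi$ in $\Omega_+$ and $P=(1,\beta)^T/\alpha$ in $\Omega_-$. We claim that $|P|\le1+C\delta$. In $\Omega_+$ this is \eqref{bound}.

In $\Omega_-$, we may assume by density that $u\in C_c^\infty(-\infty,0)$. Then $\alpha=a(\cdot;u)$, and it has no zero in $\Omega_-$ because $M(u)<2\pi$. So $P$ is bounded and holomorphic, by Proposition \ref{known}(b). We have $|P|=1$ on the negative axis and $|P|\le1+C\delta$ on the imaginary axis. The maximum principle gives the claim.

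At $k_*=e^{i\pi/4}$ or $e^{3i\pi/4}$ we have $P=e_1+O(\delta)$. Let $\mu$ be the harmonic measure of the corresponding quadrant at $k_*$. Then
\[
\int|P-e_1|^2\,d\mu=\int|P|^2\,d\mu+1-2\re P_1(k_*)\lesssim\delta .
\]
Also, the singular measure of $P_1$, normalized at $k_*$, has mass $O(\delta)$. So, as $\delta\to0$, the boundary values of $\psi$ tend to $e_1$ locally in measure, and the singular measure of $P_1$ tends to zero.

For general $u$, write $\psi[u]=H_R\psi^R$. Here $\psi^R$ is the Jost function at $x=-R$, and $H_R$ is $e^{ikR}$ times the transfer matrix across $[-R,0]$. The small case applies to $\psi^R$, with $\delta\to0$ as $R\to\infty$, uniformly on compact sets of $u$.

The matrix $H_R$ is entire in $z$, invertible, and continuous in $u$. Gronwall's inequality gives $|H_R|\le e^{C_R|z|}$ in $\C_+$, so $H_R\in N^+(\Omega_-)$. Hence the singular denominator of $\psi[u]$ in $\Omega_-$ divides that of $1/P_1$, for every large $R$. Letting $R\to\infty$ proves (a).

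Near each compact subinterval of $(0,\infty)$, the matrices $H_R^{\pm1}$ are bounded. So $\sigma(\psi[u])=\sigma(\psi^R)\le\sigma(P_1)$, and (c) follows.

For real $k$, $H_R$ preserves the form $|Y_1|^2+\operatorname{sgn}(k)|Y_2|^2$. Since $\psi^R\to e_1$ in measure, this gives the identity in (b). It also gives $|H_R|\lesssim|\psi[u]||\psi^R|$, so $H_R$ is bounded in measure uniformly in $R$. If $u^n\to u$, write
\[
\psi[u^n]-\psi[u]=(H_R^n-H_R)\psi^{R,n}+H_R(\psi^{R,n}-\psi^R).
\]
Letting $n\to\infty$ and then $R\to\infty$ proves the continuity.
\end{proof}

\begin{lemma}\label{half}
Let $\Delta\subset\C_+$ be a half-disc with diameter on $\R$, and fix $k_*\in\Delta$. Let the matrix $F$ and the scalar $h$ be holomorphic in $\Delta$ and continuous on $\overline\Delta$. Suppose that $|F|\le1$ on the diameter, and that $|h|\le1$ and $|hF|\le1$ in $\Delta$. Then, in the concentric half-disc of half the radius,
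\[
\log|F(k)|\lesssim\im k\cdot\log(1/|h(k_*)|).
\]
\end{lemma}

\begin{proof}
On the arc, the harmonic measures of $\Delta$ satisfy $\mu_k\lesssim(\im k)\,\mu_{k_*}$. Both $\log|F|$ and $\log|h|$ are subharmonic. Therefore
\[
\log|F(k)|\le\int_{\rm arc}\log\frac1{|h|}\,d\mu_k\lesssim\im k\int_{\partial\Delta}\log\frac1{|h|}\,d\mu_{k_*}\le\im k\cdot\log\frac1{|h(k_*)|}.\qedhere
\]
\end{proof}

\begin{lemma}\label{H2}
Let $u^n$ be Schwartz and bounded in $L^2$. Suppose that $a_n=a(\cdot;u^n)$ converges to $a=a(\cdot;u)$ uniformly on closed sectors, for some $u\in L^2$. Along a subsequence, there are a sector $\Gamma=\{\omega<\arg k<\pi\}$ and rational functions $p_n\to p\not\equiv0$, uniformly bounded in $\Gamma$, such that
\[
\xi_\pm^n=p_n\psi_\pm[u^n]/a_n
\]
is bounded in $H^2(\Gamma)$. In particular, $a$ has no singular inner factor on $(-\infty,0)$.
\end{lemma}

\begin{proof}
Choose $\omega>\pi/2$ so that $a$ has no zero on the ray $\arg k=\omega$. Then $|a_n|\ge c$ on this ray for large $n$. The number of zeros $\lambda_j^n$ of $a_n$ in $\Gamma$ is at most $M(u^n)/2\pi$. Put
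\[
p_n(k)=\prod_j\frac{k-\lambda_j^n}{k-|\lambda_j^n|},\qquad
h_n(k)=p_n(k)\overline{p_n(\bar k)}\ \frac{\alpha_-\alpha_++\beta_-\beta_+}{a_n}.
\]
The $p_n$ are uniformly bounded in $\Gamma$. A subsequence converges to a nonzero rational function, even if some $|\lambda_j^n|$ tends to $0$ or $\infty$.

Each $h_n$ and each $\xi^n_\pm$ is bounded and holomorphic in $\Gamma$. By \eqref{bound}, these functions are uniformly bounded on the ray and at any fixed $k_*\in\Gamma$ with $a(k_*)\ne0$.

On the negative axis, $a_n=\alpha_-\alpha_+-\beta_-\beta_+$ and $|\beta_\pm|^2=|\alpha_\pm|^2-1$. Hence
\[
\re h_n=|p_n|^2\,\frac{|\alpha_-|^2+|\alpha_+|^2-1}{|a_n|^2}\ge\frac12|\xi_\pm^n|^2 .
\]
The mean value property of $\re h_n$ at $k_*$ now gives the $H^2$ bound.

Finally, $p^2/a=\lim\det(\xi^n_-,\xi^n_+)$ belongs to $H^1(\Gamma)$. This gives the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
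Precompactness follows from Proposition \ref{known}(d). Suppose that $q(t_n,\cdot+x_n)\to q_\infty$ in $L^2_{\loc}$. Put
\[
k_0=-v/4,\quad\theta_n=kx_n+2k^2t_n,\quad a=a(\cdot;q_0),\quad a_\infty=a(\cdot;q_\infty).
\]
Choose Schwartz solutions $q^n$ with $q^n(0)\to q_0$ and $\|q^n(t_n)-q(t_n)\|_2\to0$. Write $a_n=a(\cdot;q^n)$ and
\[
\psi^n_\pm=\psi_\pm[q^n(t_n,\cdot+x_n)],\qquad\chi^n_\pm=\psi_\pm[q^n(0)],\qquad\chi_\pm=\psi_\pm[q_0].
\]

By \eqref{bound}, along a subsequence the Jost functions of $q^n(t_n,\cdot+x_n)$ converge locally uniformly in $(x,k)$. The limits are bounded in $x$ and solve the same equations as the Jost functions of $q_\infty$. A Wronskian computation at $\mp\infty$ shows that they are multiples of the latter. Thus
\begin{equation}\label{A}
\psi_\pm^n\to\psi_\pm^\infty=A_\pm\,\psi_\pm[q_\infty],\qquad a=A_-A_+a_\infty,
\end{equation}
with $A_\pm$ holomorphic in $\C_+$. In particular, each zero of $a_\infty$ is a zero of $a$ of at least the same order.

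Let $\Pi_n$ be the transfer matrix of the Lax pair of $q^n$ from $(0,0)$ to $(t_n,x_n)$. By Proposition \ref{known}(b),
\begin{equation}\label{F}
F_n:=e^{i\theta_n}\Pi_n=\big(\psi_-^n,\ e^{2i\theta_n}\psi_+^n\big)\big(\chi_-^n,\ \chi_+^n\big)^{-1}.
\end{equation}
Note that $|e^{2i\theta_n}|=\exp(-2\im k\,(x_n+4t_n\re k))$. In Steps 1, 2 and 4 we work in $\re k>k_0$, where this tends to zero. The region $\re k<k_0$ is treated in the same way, with the signs $\pm$ exchanged and $\theta_n$ replaced by $-\theta_n$.

\smallskip\emph{Step 1: zeros.}
Away from the zeros of $a$, the matrix $F_n$ converges to $F=\psi_-^\infty\otimes\chi_+^\perp/a$, where $Y^\perp=(Y_2,-Y_1)$. By the maximum principle, $F$ is holomorphic in $\C_+\cap\{\re k>k_0\}$. By \eqref{A},
\begin{equation}\label{tensor}
a_\infty\ \psi_+^\infty\otimes F=\psi_+[q_\infty]\otimes\psi_-[q_\infty]\otimes\chi_+^\perp .
\end{equation}
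The right side never vanishes. Hence $a_\infty$ has no zero in this region.

\smallskip\emph{Step 2: the positive axis away from $k_0$.}
Take a small half-disc centered at a point to the right of both $0$ and $k_0$. On its diameter $F_n$ is unitary. Inside it, $a_n$ and $a_nF_n$ are uniformly bounded, by \eqref{bound} and \eqref{F}. By Lemma \ref{half}, $F$ is bounded near the center, with boundary values of norm at most $1$. The same is true of $\psi^\infty_+$, by \eqref{bound}.

By Lemma \ref{bv}, the right side of \eqref{tensor} has boundary values of norm $1$ and no common singular factor. Thus, near the center, $\sigma(a_\infty)=0$ and $|a_\infty|\ge1$ a.e. Since $a_\infty$ is the determinant of two unit vectors, $|a_\infty|=1$ a.e.\ there.

\smallskip\emph{Step 3: no atom at $k_0$, when $0<k_0<\infty$.}
Let $\nu=\nu(a)$ and $S(k)=\exp(-i\nu/(k-k_0))$. Here we use the Jost functions $\hat\psi_\pm^n$ of $q(t_n,\cdot+x_n)$ itself. They have the same limits $\psi^\infty_\pm$.

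Fix $n$. Approximate $q$ by Schwartz solutions on $[0,t_n]$, and apply Lemma \ref{half} to the corresponding matrices \eqref{F}. In the limit, $(\hat\psi_-^n,e^{2i\theta_n}\hat\psi_+^n)(\chi_-,\chi_+)^{-1}$ is holomorphic and bounded in a fixed half-disc $\Delta\subset\Omega_+$ centered at $k_0$. The bound depends on $n$.

By Lemma \ref{bv}(c), we can choose linear forms $\ell_1,\ell_2$ on $\C^2$ with
\[
\nu(\ell_1\psi_\pm[q_\infty])=\nu(\ell_2\chi_\pm)=0 .
\]
Indeed, each of these four conditions excludes only a proper subspace of forms. Put
\[
f_n=\ell_1(\hat\psi_-^n)\,\ell_2(\chi_+),\qquad g_n=\ell_1(\hat\psi_+^n)\,\ell_2(\chi_-).
\]
These functions are uniformly bounded in $\Omega_+$, and they have limits $f_\infty,g_\infty$. The bounded matrix above has a scalar coefficient $(f_n-e^{2i\theta_n}g_n)/a$, and $a/S$ is bounded. Hence
\[
f_n-e^{2i\theta_n}g_n=Sh_n,\qquad h_n\in H^\infty(\Delta).
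\]
We eliminate the exponential by differentiating in $k$:
\begin{equation}\label{J}
J_n:=f_n'g_n-f_ng_n'-2i\theta_n'f_ng_n=(Sh_n)'g_n-Sh_n(g_n'+2i\theta_n'g_n).
\end{equation}

Let $H\subset\Delta$ be a small disc tangent to $\R$ at $k_0$. In $H$ we have $\im k\gtrsim|k-k_0|^2$, and $|S|$ is a positive constant on $\partial H\setminus\{k_0\}$. Apply Cauchy's estimates to both expressions in \eqref{J}. The first gives $|(k-k_0)^2J_n|\lesssim t_n$ in $H$, uniformly in $n$. The second shows that $(k-k_0)^2J_n/S$ is bounded in $H$ for each $n$. By the maximum principle,
\[
|(k-k_0)^2J_n|\lesssim t_n|S|\quad\text{in }H,
\]
uniformly in $n$.

Now $J_n/t_n\to-8i(k-k_0)f_\infty g_\infty$. Therefore $|(k-k_0)^3f_\infty g_\infty|\lesssim|S|$ in $H$, and \eqref{atom} gives $\nu(f_\infty g_\infty)\ge\nu$. On the other hand, \eqref{A} gives
\[
a_\infty f_\infty g_\infty=a\prod_\pm\ell_1(\psi_\pm[q_\infty])\,\ell_2(\chi_\pm).
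\]
So $\nu(a_\infty)+\nu(f_\infty g_\infty)=\nu$. We conclude that $\nu(a_\infty)=0$.

\smallskip\emph{Step 4: the negative axis.}
For $k<0$, the map $Y\mapsto Y^*=(\bar Y_2,\bar Y_1)^T$ commutes with $SU(1,1)$. We have
\[
\chi^n_-=a_n(\chi^n_+)^*+b_n\chi_+^n,\qquad b_n=\det((\chi_+^n)^*,\chi_-^n),\qquad|a_n|^2-|b_n|^2=1.
\]
Applying $\Pi_n$ gives $\psi_-^n=a_n(\psi_+^n)^*+b_ne^{2i\theta_n}\psi_+^n$.

Use Lemma \ref{H2} with $u^n=q^n(t_n,\cdot+x_n)$ and $u=q_0$. Multiplying the last identity by $|p_n/a_n|^2$, we get
\[
\frac{\bar p_n}{\bar a_n}\,\xi_-^n=p_n(\xi_+^n)^*+\frac{\bar p_nb_n}{\bar a_n}\,e^{2i\theta_n}\xi_+^n .
\]
The coefficients $\bar p_n/\bar a_n$, $p_n$ and $\bar p_nb_n/\bar a_n$ are uniformly bounded. They converge locally in measure, by Lemma \ref{bv}(b).

A bounded sequence in $H^2$ that converges in the interior also converges weakly on the boundary. So $\xi_\pm^n\rightharpoonup p\psi_\pm^\infty/a$ in $L^2_{\loc}(-\infty,0)$. The same principle, in small half-discs, gives $e^{2i\theta_n}\xi_+^n\rightharpoonup0$ in $L^2_{\loc}(k_0,0)$. Hence $\psi_-^\infty=a(\psi_+^\infty)^*$ a.e.\ on $(k_0,0)$.

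The functions $A_\pm$ are nonzero and of bounded type in $\Gamma$. It follows that $\psi_-[q_\infty]=c(k)\,\psi_+[q_\infty]^*$ a.e.\ on $(k_0,0)$, for some scalar $c(k)$. By Lemma \ref{bv}(b), $|c|=1$ and $a_\infty=c$.

\smallskip\emph{Step 5: conclusion.}
We have shown that $|a_\infty|=1$ a.e.\ on $\R$. The function $a_\infty$ is bounded in $\overline{\Omega_+}\cap\C_+$, and it belongs to $N^+(\Omega_-)$. So it is bounded in $\C_+$, and hence inner.

Its singular measure vanishes on $(0,\infty)$ by Steps 2 and 3. It vanishes on $(-\infty,0)$ by Lemma \ref{H2}, applied to Schwartz approximations of $q_\infty$. It vanishes at $0$ and $\infty$ because $a_\infty$ has nonzero limits there along the imaginary axis. Thus $a_\infty$ is a Blaschke product. By Step 1, its zeros satisfy $\re k=k_0$.

If the product is finite, Lemma \ref{recog} shows that $q_\infty$ is a multi-soliton or zero. If it is trivial, then $M(q_\infty)$ is a multiple of $4\pi$, and it is at most $M(q_0)$. This gives the last assertion.
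\end{proof}

\section{Proof of the stability theorems}\label{proofs}

\begin{proof}[Proof of Theorem \ref{T1}]
(i) Suppose that the assertion fails for some $\eta$, along solutions with $q^n(0)\to Q$ and at times $t_n$. By Proposition \ref{gwp}, after halving $\eta$ we may take the $q^n$ to be Schwartz.

By Lemma \ref{recog}, along a subsequence $q^n$ has eigenvalues $\lambda_j^n\to\lambda_j$, and $M(q^n)-4\sum\varphi_j^n\to0$. The eigenvalues and the mass are conserved. Removing these eigenvalues at time $t_n$ shows that Proposition \ref{glue} applies to $q^n(t_n)$. This is a contradiction.

(ii) For Schwartz data, combine Lemma \ref{quad} with Proposition \ref{lip}.

For general $q_0$ with $\varepsilon>0$, take Schwartz data $q^n(0)\to q_0$, and let $\tilde Q^n$ be the corresponding $N$-soliton solutions. Their spectra converge to the eigenvalues $\tilde\lambda_j$ of $q_0$ in $O$. By Lemma \ref{limit}, a subsequence of $\tilde Q^n(0)$ converges weakly to the end $\tilde Q(0)$ of a chain with these parameters.

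Since $\|\tilde Q(0)-q_0\|_2\lesssim\varepsilon$, the mass formula \eqref{shift} forces this chain to be full. So the masses converge, and $\tilde Q^n(0)\to\tilde Q(0)$ in $L^2$. Proposition \ref{gwp} lets us pass to the limit at each time. If $\varepsilon=0$, take the solution with data $Q$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{T2}]
By symmetry and Proposition \ref{gwp}, we may assume that $q_0$ is Schwartz and that $\|q_0-q_a\|_2=\varepsilon$ is small. Let $\lambda=me^{i\varphi}$ be the eigenvalue from Lemma \ref{sqrt}.

Remove it at time $t$, and apply Proposition \ref{rigid} with $\delta\approx\varepsilon^{1/4}$. This shows that $q(t)$ is within $C\varepsilon^{1/4}$ of the orbit $\mathcal O_m$ of $\sqrt{4m}\,q_a(4m\,\cdot)$.

At $t=0$ we get $\dist(q_a,\mathcal O_m)\lesssim\varepsilon^{1/4}$. Translations and phase rotations are isometries that act transitively on both orbits. So every point of $\mathcal O_m$ is within $C\varepsilon^{1/4}$ of $\mathcal O$.
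\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
We begin with (ii). By Lemma \ref{quad}, any further eigenvalue of $q_0$ has argument $O(\varepsilon^2)$, and hence negative velocity. So the hypothesis holds for $v\ge0$.

Under the hypothesis, Theorem \ref{T3} shows that $q_\infty$ is a multi-soliton or zero, and that its eigenvalues are among the $\tilde\lambda_j$ with velocity $v$. Let $\tilde q_\infty$ be a limit of $\tilde Q(t_n,\cdot+x_n)$. Then $\|q_\infty-\tilde q_\infty\|_2\lesssim\varepsilon$.

By Lemmas \ref{limit}, \ref{unique} and \ref{recog}, $\tilde q_\infty$ is zero or a bright multi-soliton with spectrum in $O$. Lemma \ref{quad}, with a larger disc, gives $E(q_\infty)\lesssim\varepsilon^2$. But $E(q_\infty)$ is $4\pi$ times the number of algebraic components of $q_\infty$. So there are none.

We now prove (i), in three cases.

\smallskip\emph{Bright solitons with positive velocity.}
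Apply (ii) with $N=1$ and $x_n=\tilde vt_n$, where $\tilde v>0$ is the velocity of $\tilde Q$. Every limit of $q(t,\cdot+\tilde vt)$ is within $C\varepsilon$ of a phase rotation of $\tilde Q(0)$. In particular it is nonzero, so it is a 1-soliton with spectrum $\tilde\lambda_1$.

These 1-solitons form a compact part of a single orbit, and $q(t,\cdot+\tilde vt)$ approaches that part in a metric for $L^2_{\loc}$. Choosing a nearest point defines $y(t)$ and $\gamma(t)$.

\smallskip\emph{Algebraic solitons.}
By the symmetries, let $\|q_0-q_a\|_2=\varepsilon$ be small. Take Schwartz solutions with $q^n(0)\to q_0$. Along a subsequence, their eigenvalues from Lemma \ref{sqrt} converge to some $\lambda_+\in\Lambda$ near $-1/4$. If $q_0$ has an eigenvalue in $\Omega_-$, it equals $\lambda_+$ by Hurwitz's theorem.

Removing these eigenvalues gives solutions $r^n$ with
\[
M(r^n)\to M(q_0)-4\arg\lambda_+\lesssim\sqrt\varepsilon .
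\]
By Lemma \ref{limit}, we may assume that $r^n(0)\rightharpoonup r_0$, and that there is a step from $r_0$ to $q_0$ with parameter $\lambda_+$. Then \eqref{shift} gives $M(r_0)\ge\lim M(r^n)$, so the convergence is strong. Let $r$ be the solution with data $r_0$. By Proposition \ref{gwp} and Lemma \ref{limit}, for each $t$ there is a step of index $1$ from $r(t)$ to $q(t)$ with parameter $\lambda_+$.

Let $y(t)$ be a zero of $\vartheta$ for this step, and let $\gamma(t)=\arg(iB)$ at that point. By Proposition \ref{rigid}, $q(t)$ is close to a phase rotation of $q_a(\cdot-y(t))$, uniformly in $t$. The flow is continuous at $q_a$, which has velocity $1$. So, for small $\varepsilon$,
\[
|y(t+s)-y(t)-s|\le\tfrac12\qquad\text{for all }t\text{ and }0\le s\le1 .
\]
Hence $y(t)\to+\infty$.

The mass of $r$ is small, so all its eigenvalues have negative velocity. Theorem \ref{T3} now gives $r(t,\cdot+y(t))\to0$ in $L^2_{\loc}$. By Lemma \ref{limit}, $e^{-i\gamma(t)}q(t,\cdot+y(t))$ converges in $L^2_{\loc}$. The limit is the end of the step from $0$ with parameter $\lambda_+$, $\vartheta(0)=0$ and $iB(0)>0$. This is a 1-soliton.

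\smallskip\emph{Nonpositive velocity.}
As for the cubic NLS equation, the obstruction is a breather. After a small perturbation, we may assume that the soliton $Q_1$ has spectrum $\lambda_1$ with $\re\lambda_1>0$. Let $v=-4\re\lambda_1$, and let $\lambda_2=\re\lambda_1+i\eta$ with $\eta>0$ small. Put
\[
\Phi^j=(e^{-i\theta_j},e^{i\theta_j})^T,\qquad\theta_j=\lambda_jx+2\lambda_j^2t=\lambda_j(x-vt)-2|\lambda_j|^2t .
\]
Up to symmetries, $\Phi^1$ generates $Q_1$, with matrix $D_1$. The solution $D_1(\lambda_2)\Phi^2$ generates a step of index $1$ from $Q_1$ to a 2-soliton solution $u=G^2Q_1+2iGB$.

In this step $|\vartheta|+|B|\lesssim\varphi_2$, and \eqref{shift} gives
\[
4\varphi_2=4\|B\|_2^2+O(\|B\|_\infty\|Q_1\|_1).
\]
So $u(0)\to Q_1(0)$ in $L^2$ as $\eta\to0$.

The function $u(t,\cdot+vt)$ depends on $t$ only through two phases. It therefore stays in an $L^2$-compact set of 2-solitons. Every local limit of its translates is zero or a 2-soliton, and never a 1-soliton.
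\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{T2}]
Let $G,B,D$ be as in \eqref{alg}, and let $q_0=q_a+sf$ with $f\in C_c^\infty$. The Jost functions of $q_a$ are the columns of $-D/(k+\frac14)$. To the left of the support of $f$, $q_0$ has the same $\psi_-$, and to the right it has the same $\psi_+$. Hence
\[
\mathcal A(k,s)=(k+\tfrac14)^2a(k;q_0)
\]
extends holomorphically to a neighborhood of $(-\frac14,0)$, and $\mathcal A(k,0)=(k+\frac14)^2$. Differentiating the Wronskian gives
\[
\partial_s\mathcal A(-\tfrac14,0)=z\int\big(fD_{21}D_{22}+\bar fD_{11}D_{12}\big)\,dx=\frac i8\im\int\bar fB(1+G)\,dx .
\]
Choose $f$ so that this equals $-2i$. By Rouch\'e's theorem, $q_0$ has an eigenvalue
\[
\lambda_s=-\tfrac14+(1+i)\sqrt s+o(\sqrt s).
\]

Put $\eta=\im\lambda_s$. By the proof of Theorem \ref{T4}, $q(t)$ converges in $L^2_{\loc}$, modulo symmetries, to the 1-soliton $Q_+$ with spectrum $\lambda_s$ centered at $0$. By weak lower semicontinuity,
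\[
\liminf_{t\to\infty}\dist(q(t),\mathcal O)\ge\dist(Q_+,\mathcal O\cup\{0\}).
\]

Formula \eqref{classical} gives $|Q_+(x)|\lesssim\eta e^{-2\eta|x|}$ for $|x|\ge1/\eta$. So, on $\{|x|>R/\eta\}$ with $R\ge1$, the $L^2$ norm of $Q_+$ is $O(\sqrt\eta\,e^{-2R})$. On the same set, every element of $\mathcal O$ has norm at least $c\sqrt{\eta/R}$, because $|q_a|=2/\langle x\rangle$. Fix $R$ large. Since also $\|Q_+\|_2\ge1$, we obtain
\[
\dist(Q_+,\mathcal O\cup\{0\})\gtrsim\sqrt\eta\approx s^{1/4}.\qedhere
\]
\end{proof}

\end{document}
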